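\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\epsilon}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}

\begin{document}
\title{Compact connected groups and finite Kazhdan sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
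A countable precompact group has property (T) exactly when it contains a finite Kazhdan set of its completion. We determine the connected groups that arise as such completions. We show that:
(a) a compact connected group has a finite Kazhdan set if and only if it has no non-trivial homomorphism to the circle and the number of its simple quotients of dimension $\le d$ is at most exponential in $d$;
(b) for products of simply connected compact simple Lie groups this holds if and only if there are $e^{O(n^2)}$ irreducible representations of dimension $n$, so that the bound of Wassermann and of de la Harpe, Robertson and Valette is both sharp and sufficient;
(c) every quantum expander, after its dimension is multiplied by a constant, gives a uniform spectral gap in all representations of the special unitary group.
We also construct a discrete Kazhdan group which is dense in an infinite product of special unitary groups, and a non-compact precompact Abelian group with property (T).
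\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a topological group, and let $\widehat G_n$ be the set of classes of its $n$-dimensional irreducible unitary representations. Property (T) asks for a compact Kazhdan set in $G$ (the definitions are in Section~\ref{s:prelim}). The existence of a \emph{finite} Kazhdan set, often called strong property (T), is a serious restriction even when $G$ is compact. The following facts are classical:
\begin{enumerate}
\item the circle has no finite Kazhdan set;
\item every compact connected semisimple Lie group has one, by the work of Margulis, Sullivan and Drinfeld on the Ruziewicz problem \cite{Mar,Sul,Dr} (see \cite{Sh1}, and also \cite{BG,BdS});
\item if $G$ has one, then $\widehat G_n$ is finite \cite{Wang}, and indeed $|\widehat G_n|\le e^{O(n^2)}$, by the packing argument of Wassermann \cite{Was} and of de la Harpe, Robertson and Valette \cite{HRV}.
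\end{enumerate}

Ferrer, Hern\'andez and Uspenskij \cite{FHU} studied property (T) for \emph{precompact} groups, the dense subgroups of compact groups. They proved that a countably infinite precompact group with property (T) is metrizable, is not Abelian, and has a finite Kazhdan set. Bekka \cite{Bek} had shown that a locally compact Kazhdan group has a finite Kazhdan set if and only if its Bohr compactification has one. Both results lead to the same question: which compact groups have a finite Kazhdan set? We answer it for connected groups.

Beyond Lie groups the question is one of uniformity, in the rank and in the number of simple factors. Uniformity in the rank for the groups $\SU(n)$, taken one at a time, was conjectured by Lubotzky. It was proved recently by Anshu, Balasubramanian, Haferkamp, Harrow and Tan \cite{ABHHT}, who used a theorem of Baer and Haah \cite{BH}. Concerning the number of factors, Pisier \cite{Pis} found $e^{cn^2}$ tuples of unitary $n\times n$ matrices, of bounded length, which are mutually separated quantum expanders. This gives a spectral gap in the representations $\pi_x\otimes\bar\pi_{x'}$, where the $\pi_x$ are the standard representations of the factors, but it leaves all the other representations of the product untouched. For large powers of finite simple groups of Lie type, expansion was established by Kassabov \cite{Kas} and by Lubotzky and Shomroni \cite{LS}. In high rank their proofs rest on unipotent subgroups, which compact Lie groups lack. Finite groups also stay far below the bound in (3): Jezernik \cite{Jez} showed that for them $n^2$ can be replaced by $n\log n$.

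For a compact connected group $K$, let $s_d(K)$ be the number of closed normal subgroups $N$ such that $K/N$ is a simple Lie group with trivial center and of dimension at most $d$. Our main result is the following.

\medskip
{\bf Theorem~\ref{t:class}.} {\em For a compact connected group $K$ the following are equivalent:
\begin{enumerate}
\item[(a)] some countable dense subgroup of $K$ has property (T) in the induced topology;
\item[(b)] $K$ has a finite Kazhdan set;
\item[(c)] $\widehat K_1$ is trivial, and there is a constant $a$ such that $s_d(K)\le a^d$ for all $d$.
\end{enumerate}
In this case the size of the Kazhdan set and its constant can be chosen to depend only on $a$. If $K$ is a product of simply connected simple Lie groups, these conditions are also equivalent to
\begin{enumerate}
\item[(d)] there is a constant $a'$ such that $|\widehat K_n|\le (a')^{n^2}$ for all $n$.
\end{enumerate}}
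\medskip

For example, $\prod_{n\ge2}\SU(n)^{m_n}$ has a finite Kazhdan set if and only if $m_n\le e^{O(n^2)}$. Thus the exponent $n^2$ in (3) is attained by a finitely generated precompact group with property (T). The theorem also gives a positive solution of the Ruziewicz problem for all groups satisfying (c) (Corollary~\ref{c:mean}). Its special case $K=\SU(n)$ recovers the existence of the expanders of \cite{ABHHT}, by an independent proof.

The heart of the matter is a passage from the representations $\pi_x\otimes\bar\pi_{x'}$ to all representations.

\medskip
{\bf Theorem~\ref{t:lift}.} {\em Let $u_1,\dots,u_m\in\prod_{x\in I}\SU(n_x)$ be a $\gamma$-expanding tuple (Definition~\ref{d:exp}). If $k\ge k_0(m,\gamma)$, then $\SU(k)\otimes1$ and the $m$ block matrices $\operatorname{diag}(u_j,1,\dots,1)$ form a Kazhdan set in $\prod_{x\in I}\SU(kn_x)$, with a constant that depends only on $m$, $\gamma$ and $k$.}
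\medskip

This is a counterpart for compact groups of the theorems on universal lattices \cite{Sh2,Kas,EJ}, which turn generators of a ring into a Kazhdan set of a group of matrices over that ring. Here the generators must be expanding, and that condition is necessary (Remark~\ref{r:nec}).

Finally we give two examples. By Wang's theorem, the Bohr compactification of a discrete Kazhdan group is metrizable. The first example shows that it can be infinite-dimensional. The second answers Question~7.1 of \cite{FHU}.

\medskip
{\bf Theorem~\ref{t:discrete}.} {\em The product of the groups $\SU(24(p^2+p))$ over all primes $p$ has a dense subgroup which has property (T) as a discrete group.}

\medskip
{\bf Theorem~\ref{t:abelian}.} {\em There is a non-compact precompact Abelian group with property (T).}

\section{Preliminaries: Kazhdan sets and quantum expanders}\label{s:prelim}

Representations are unitary and strongly continuous. For a vector $v$ in a representation $\pi$ of $G$ and a set $Q\subseteq G$, put
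\[
|v|_Q=\sup_{g\in Q}\|\pi(g)v-v\|.
\]
We call $Q$ a \emph{Kazhdan set with constant} $\eps>0$ if every representation containing a unit vector $v$ with $|v|_Q<\eps$ contains a non-zero invariant vector. Note that $|v|_{QQ'}\le|v|_Q+|v|_{Q'}$. We use the following standard facts about a compact group $K$ (see \cite{BHV}).
\begin{enumerate}
\item[(K1)] If $Q$ is a Kazhdan set with constant $\eps$, then $|v|_K\le 2|v|_Q/\eps$ for every vector of every representation.
\item[(K2)] $K$ is a Kazhdan set in itself, with constant $1$.
\item[(K3)] If $Q$ is finite and $|v|_Q\ge\eps$ for all unit vectors of all non-trivial irreducible representations, then $Q$ is a Kazhdan set with constant $\eps/\sqrt{|Q|}$.
\item[(K4)] A Kazhdan set $Q$ generates a dense subgroup $G$. Every representation of the precompact group $G$ extends to $K$, so $Q$ is a Kazhdan set in $G$.
\end{enumerate}

We write $M_n$ for the algebra of complex $n\times n$ matrices, $\tau=\Tr/n$ for its normalized trace, and $\|X\|_\HS=(\Tr X^*X)^{1/2}$. For an operator $T$ we write $|T|^2=T^*T$, and $T[y]=(Ty,y)$ if $T$ is Hermitian.

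\begin{defn}\label{d:exp}
Let $0<\gamma\le1$. A tuple $u_1,\dots,u_m$ in $\prod_{x\in I}\SU(n_x)$ is \emph{$\gamma$-expanding} if
\[
\sum_{j=1}^m\|u_{j,x}X-Xu_{j,x'}\|_\HS^2\ge\gamma\|X\|_\HS^2
\]
for all $x,x'\in I$ and all $n_x\times n_{x'}$ matrices $X$, where $X$ is required to have trace zero when $x=x'$.
\end{defn}

When $I$ is a point, this is the usual notion of a quantum expander.

We fix the notation for the next two sections. Let $I$ be finite and let $u_1,\dots,u_m\in\prod_x\SU(n_x)$. Put
\[
B=\bigoplus_{x\in I}M_{n_x},\qquad G=\prod_{x\in I}\SU(kn_x)\subseteq M_k\otimes B,\qquad L=\SU(k)\otimes1\subseteq G.
\]
Let $F$ be the free group on the letters $u_1,\dots,u_m$. A word $w\in F$ and its value in $B$ are denoted by the same symbol. With $E_{ab}$ the matrix units of $M_k$, put
\[
d(w)=E_{11}\otimes w+(1-E_{11})\otimes1\in G.
\]
Let $\mu$ be the probability measure on $F$ with mass $1/2$ at $1$ and mass $1/(4m)$ at each $u_j^{\pm1}$. Let $S$ be its support and $\mu^t$ its $t$-th convolution power.

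If $\pi$ is a representation of $G$ on a finite-dimensional space $V$, let $J:M_k\otimes B\to\End V$ be its complexified differential, extended by zero on the center of $M_k\otimes B$. This is a homomorphism of Lie algebras with $J(X^*)=J(X)^*$ and $\pi(g)J(X)\pi(g)^{-1}=J(gXg^{-1})$. We split it into a traceless part and a scalar part:
\[
J(E_{ab}\otimes w)=J_{ab}(w)+\delta_{ab}Z(w),\qquad Z(w)=\tfrac1kJ(1\otimes w).
\]
Then $\sum_aJ_{aa}(w)=0$ and $J_{ab}(w)^*=J_{ba}(w^{-1})$.

\section{Almost invariant vectors}

In this section we show that an almost invariant vector correlates with a vector on which a certain Laplacian is bounded (Proposition~\ref{p:drift}). The tuple need not be expanding here. The letter $C$ denotes constants that depend \emph{only on $m$} and may change from line to line.

Fix $\rho\in[1/2,1)$ and assume that $(k-2)(1-\rho)\ge3$. The measure $\nu=\sum_{t\ge0}\rho^t\mu^t$ on $F$ is symmetric, has mass $(1-\rho)^{-1}$, and satisfies
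\begin{equation}\label{e:nu}
\mu*\nu=\nu*\mu=(\nu-\delta_1)/\rho .
\end{equation}
In particular,
\begin{equation}\label{e:quasi}
\nu(uw)\le8m\,\nu(w),\qquad \nu(wu)\le 8m\,\nu(w)\qquad(u\in S,\ w\in F).
\end{equation}
Write $w^u=uwu^{-1}$ and $Z_u(w)=Z(w^u)-Z(w)$, and define positive operators on $V$ by
\begin{gather*}
R_{ab}=\sum_w\nu(w)|J_{ab}(w)|^2,\qquad R=\sum_{a,b}R_{ab},\qquad N=\sum_b(R_{1b}+R_{b1}),\\
W=\sum_{u,w}\mu(u)\nu(w)|Z_u(w)|^2 .
\end{gather*}
The operators $R$ and $W$ commute with $\pi(L)$. For $T\in\End V$ put $T^u=\pi(d(u))T\pi(d(u))^{-1}$.

\begin{lem}\label{l:drift}
There is $c_0=c_0(m)\in(0,1/4]$ such that $D=R+c_0kW$ has the following properties:
\begin{enumerate}
\item[(i)] $\pm(D^u-D)\le C(N+W)$ for every $u\in S$;
\item[(ii)] $\sum_u\mu(u)(D^u-D)[y]\ge\frac{1-\rho}kD[y]$ for every $L$-invariant vector $y$.
\end{enumerate}
\end{lem}

\begin{proof}
For $b>1$ we have $J_{1b}(w)^u=J_{1b}(uw)$ and $J_{b1}(w)^u=J_{b1}(wu^{-1})$. The other off-diagonal entries are unchanged. Put
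\[
Y_u(w)=J(E_{11}\otimes(w^u-w))=J_{11}(w^u)-J_{11}(w)+Z_u(w).
\]
Then $Z(w)^u=Z(w)+Y_u(w)/k$ and $J_{aa}(w)^u=J_{aa}(w)+(\delta_{a1}-1/k)Y_u(w)$. Since $\sum_aJ_{aa}(w)=0$, we obtain
\begin{equation}\label{e:Ru}
\begin{split}
R^u-R={}&\sum_w\nu(w)\sum_{b>1}\bigl(|J_{1b}(uw)|^2-|J_{1b}(w)|^2\bigr)\\
&+\sum_w\nu(w)\sum_{b>1}\bigl(|J_{b1}(wu^{-1})|^2-|J_{b1}(w)|^2\bigr)\\
&+\sum_w\nu(w)\bigl(|J_{11}(w)+Y_u(w)|^2-|J_{11}(w)|^2-\tfrac1k|Y_u(w)|^2\bigr).
\end{split}
\end{equation}
By \eqref{e:quasi}, $\sum_w\nu(w)|Y_u(w)|^2\le C(R_{11}+W)$ and $\pm(R^u-R)\le C(N+W)$. Next,
\[
Z_{u'}(w)^u=Z_{u'}(w)+\tfrac1k\bigl(Y_u(w^{u'})-Y_u(w)\bigr).
\]
Any two operators satisfy $\pm(|P+Q/k|^2-|P|^2)\le(|P|^2+2|Q|^2)/k$. Hence
\begin{equation}\label{e:Wu}
\pm(W^u-W)\le C_1(R_{11}+W)/k
\end{equation}
for some $C_1=C_1(m)\ge1$. We take $c_0=1/(4C_1)$, and (i) follows.

Let $y$ be $L$-invariant. Put $c(w)=\|J_{12}(w)y\|^2$ and $\sigma=\sum_w\nu(w)c(w)$. The map $X\mapsto J(X\otimes w)y$ is $L$-equivariant. By Schur's lemma, $\|J_{ab}(w)y\|^2=(1-\delta_{ab}/k)c(w)$, and $J_{ab}(w)y$ is orthogonal to the $L$-invariant vectors $Z(w')y$. In particular $R[y]=(k^2-1)\sigma$ and $R_{11}[y]\le\sigma$.

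Evaluate \eqref{e:Ru} at $y$ and average over $u$. Since $c(1)=0$, it follows from \eqref{e:nu} that each of the first two lines contributes $(k-1)(\rho^{-1}-1)\sigma$. For the third line put $p=J_{11}(w)y$ and $q=J_{11}(w^u)y+Z_u(w)y$. As $k\ge4$,
\[
\|q\|^2-\|p\|^2-\tfrac1k\|q-p\|^2\ge\tfrac12\|q\|^2-2\|p\|^2\ge\tfrac12\|Z_u(w)y\|^2-2c(w).
\]
Together with \eqref{e:Wu} this gives
\begin{align*}
\sum_u\mu(u)(D^u-D)[y]&\ge2(k-1)(1-\rho)\sigma-2\sigma+\tfrac12W[y]-\tfrac14(\sigma+W[y])\\
&\ge k(1-\rho)\sigma+\tfrac14W[y]\ \ge\ \tfrac{1-\rho}kD[y].\qedhere
\end{align*}
\end{proof}

Put $M=k^3(1-\rho)^{-2}$ and $A=D+M$. For $1\le a\le k$ define
\[
\cJ_a:V\to\ell^2(F\times\{1,\dots,k\};V),\qquad(\cJ_ay)(w,c)=\nu(w)^{1/2}J_{ac}(w)y .
\]
The next lemma adapts the observation that positivity of the partial transpose implies the reduction criterion \cite{HH}.

\begin{lem}\label{l:reduction}
For all $y_1,\dots,y_k\in V$ we have $\|\sum_a\cJ_ay_a\|^2\le2\sum_aA[y_a]$. The same holds if $J_{ac}$ is replaced by $J_{ca}$ in the definition of $\cJ_a$.
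\end{lem}

\begin{proof}
Since $w$ commutes with $w^{-1}$,
\[
\sum_c[J_{ac}(w)^*,J_{bc}(w)]=J\Bigl(\sum_c[E_{ca},E_{bc}]\otimes1\Bigr)=-kJ_{ba}(1).
\]
Therefore
\[
\Bigl\|\sum_a\cJ_ay_a\Bigr\|^2=\sum_{a,b,c,w}\nu(w)\bigl(J_{ac}(w)^*y_b,J_{bc}(w)^*y_a\bigr)-\frac k{1-\rho}\sum_{a,b}(J_{ba}(1)y_b,y_a).
\]
By the Cauchy--Schwarz inequality and the symmetry of $\nu$, the first term has modulus at most $\sum_bR[y_b]$. Since $\nu(1)\ge1$, the second has modulus at most
\[
\sum_{a,b}\Bigl(\|J_{ba}(1)y_b\|^2+\frac{k^2}{(1-\rho)^2}\|y_a\|^2\Bigr)\le\sum_a(R+M)[y_a].
\]
In the other case the sum of commutators is $kJ_{ab}(1)$, and the estimates are the same.
\end{proof}

We say that $y\in V$ has \emph{low degree} if there is a homogeneous polynomial map $f:\R^k\to V$ of degree $8$ such that $f(he_1)=\pi(h)y$ for all $h\in\SO(k)\subseteq L$. Every $L$-invariant vector has low degree, with $f(g)=\|g\|^8y$.

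\begin{lem}\label{l:row}
If $y$ has low degree, then $(N+W)[y]\le CA[y]/k$.
\end{lem}

\begin{proof}
We have $W\le A/(c_0k)$. We estimate $\sum_cR_{1c}[y]$; the argument for $\sum_cR_{c1}[y]$ is identical. If $g=\|g\|he_1$ with $h\in\SO(k)$, then equivariance gives
\[
\Bigl\|\sum_ag_a\cJ_af(g)\Bigr\|^2=\|g\|^{18}\sum_cR_{1c}[y],\qquad A[f(g)]=\|g\|^{16}A[y].
\]
Let $g$ be a standard Gaussian vector. Multiplication by $g_a$ equals $\partial_a+\partial_a^*$, with the adjoint taken in the Gaussian $L^2$ space. If $\varphi$ is a Hilbert space valued polynomial of degree at most $8$, its Hermite expansion shows that $\sum_a\E\|\partial_a\varphi\|^2\le8\,\E\|\varphi\|^2$. Put $\varphi_a=\cJ_af$, so that $\sum_a\|\varphi_a\|^2=R[f]\le A[f]$. From $[\partial_a,\partial_b^*]=\delta_{ab}$ we get
\[
\E\Bigl\|\sum_a\partial_a^*\varphi_a\Bigr\|^2=\sum_a\E\|\varphi_a\|^2+\sum_{a,b}\E(\partial_b\varphi_a,\partial_a\varphi_b)\le9\,\E A[f].
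\]
Lemma~\ref{l:reduction} gives
\[
\E\Bigl\|\sum_a\partial_a\varphi_a\Bigr\|^2\le2\sum_a\E A[\partial_af]\le16\,\E A[f].
\]
Thus $\E\|\sum_ag_a\varphi_a\|^2\le49\,\E A[f]$. Since $\E\|g\|^{18}=(k+16)\E\|g\|^{16}$, we conclude that $\sum_cR_{1c}[y]\le49A[y]/k$.
\end{proof}

We now use $\log A$ as an operator-valued Lyapunov function. It plays the role of the valuation in Shalom's proof of relative property (T) over polynomial rings \cite{Sh2}, which was extended to free rings in \cite{Kas}. The first-order variation of $\log A$ is positive and of order at least $1/k$, while its second-order variation is $O(1/k^2)$.

\begin{prop}\label{p:drift}
For every $k\ge k_1(m,\rho)$ there is $\eps_1=\eps_1(m,\rho,k)>0$ with the following property. If $v\in V$ is an $L$-invariant unit vector with $|v|_{d(S)}\le\eps_1$, then there is $y\in V$ such that
\[
\|y\|\le1,\qquad(y,v)\ge1/4,\qquad R[y]\le M.
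\]
\end{prop}

\begin{proof}
Put $B_u=\log A^u-\log A$ for $u\in S$.

{\em Step 1.} Lemma~\ref{l:drift}(i) gives $A^u\le CA$. Applying this to $u^{-1}$ and conjugating, we also get $A\le CA^u$. The logarithm is operator monotone, so $\|B_u\|\le C$. Moreover $B_{u^{-1}}[v]=-B_u[\pi(d(u))v]$. Since $\mu$ is symmetric,
\begin{equation}\label{e:upper}
\sum_u\mu(u)B_u[v]\le C\eps_1 .
\end{equation}

{\em Step 2.} Fix $z\ge0$ and $u\in S$. Put $T=(A+z)^{-1}$, $\Delta=D^u-D$ and $y_z=Tv$. The vector $y_z$ is $L$-invariant. We have $T-T^u=T\Delta T-T\Delta T^u\Delta T$, and $T^u\le CT$ by Step~1. Hence
\[
(T-T^u)[v]\ge\Delta[y_z]-C\alpha,\qquad\text{where }\alpha=T[\Delta y_z].
\]

We claim that $y'=T\Delta y_z$ has low degree. Let $h\in\SO(k)$ and $g=he_1$, and put $d_g=hd(u)h^{-1}=\|g\|^2+gg^{\mathsf T}\otimes(u-1)$. Then
\[
\pi(h)y'=T\bigl(\pi(d_g)D\pi(d_g)^{-1}-\|g\|^8D\bigr)y_z .
\]
The operator $D$ is an absolutely convergent sum of terms $J(X)J(X')$, and conjugation replaces such a term by $J(d_gXd_g^*)J(d_gX'd_g^*)$. This is a homogeneous polynomial of degree $8$ in $g$, which proves the claim.

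Now $\alpha=(A+z)[y']\ge A[y']$. By Lemmas~\ref{l:drift}(i) and~\ref{l:row},
\[
\alpha=(\Delta y_z,y')\le C\,(N+W)[y_z]^{1/2}\,(N+W)[y']^{1/2}\le\frac Ck\,A[y_z]^{1/2}\alpha^{1/2}.
\]
Thus $\alpha\le Ck^{-2}A[y_z]$.

{\em Step 3.} Average over $u$ and apply Lemma~\ref{l:drift}(ii). If $k$ is large in terms of $m$ and $\rho$, we obtain
\[
\sum_u\mu(u)(T-T^u)[v]\ge\frac{1-\rho}k\Bigl(\frac12A[y_z]-M\|y_z\|^2\Bigr).
\]
Integrate over $z\in(0,\infty)$. The integrals of $T-T^u$, $A[y_z]$ and $\|y_z\|^2$ are $B_u$, $1$ and $A^{-1}[v]$ respectively. By \eqref{e:upper},
\[
C\eps_1\ge\frac{1-\rho}k\Bigl(\frac12-MA^{-1}[v]\Bigr).
\]
For small $\eps_1$ this forces $MA^{-1}[v]\ge1/4$. Take $y=MA^{-1}v$. Since $A\ge M$, we have $\|y\|\le1$ and $R[y]\le A[y]\le M$.
\end{proof}

\section{Products of special unitary groups}

This section is devoted to the following theorem.

\begin{thm}\label{t:lift}
For every $m$ and $\gamma$ there is $k_0$, and for every $k\ge k_0$ there is $\eps=\eps(m,\gamma,k)>0$, such that the following holds. If $I$ is any set and $u_1,\dots,u_m\in\prod_{x\in I}\SU(n_x)$ is a $\gamma$-expanding tuple, then
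\[
(\SU(k)\otimes1)\cup\{d(u_1),\dots,d(u_m)\}
\]
is a Kazhdan set with constant $\eps$ in $\prod_{x\in I}\SU(kn_x)$.
\end{thm}

Here is the plan. Suppose that an almost invariant vector lies in a tensor product of $p$ standard representations and their conjugates. On this vector, words of length $O(\log p)$ already behave like Haar distributed unitaries, however large $I$ and the $n_x$ may be. For Haar distributed unitaries the Laplacian is at least a positive power of $p$. If $\rho$ is close to $1$, the weight that $\nu$ gives to such words costs only a smaller power of $p$. This contradicts Proposition~\ref{p:drift} when $p$ is large, and we make $p$ large by taking a tensor power.

We first prove two lemmas, for which $I$ is finite and $k\ge4$. Let $\E_t$ denote the average over words $w$ with law $\mu^t$, and $\E_\infty$ the Haar average over $w\in\prod_x\mathrm U(n_x)$. Put
\[
\Omega_t=\sum_{a\ne b}\E_t|J(E_{ab}\otimes w)|^2,\qquad\Omega=\Omega_\infty .
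\]
Then $R\ge\rho^t\Omega_t$ for finite $t$. In terms of the matrix units $e^x_{ij}$ of $M_{n_x}$,
\[
\Omega=\sum_x\frac1{n_x}\sum_{a\ne b}\sum_{i,j}|J(E_{ab}\otimes e^x_{ij})|^2 .
\]
We also need the normalized Casimir operator
\[
\cC=\sum_x\frac1{kn_x}\sum_{a,b}\sum_{i,j}|J(E_{ab}\otimes e^x_{ij})|^2,
\]
which commutes with $\pi(G)$. Both $\Omega$ and $\cC$ are finite sums of operators $J(H)^2$ with $H$ Hermitian. Each $e^{-sJ(H)^2}$ is a Gaussian average over a one-parameter subgroup. By the Lie--Trotter formula, $e^{-s\Omega}$ therefore lies in the closed convex hull of $\pi(G)$ for every $s\ge0$.

Normalize the highest weight $\lambda\in\Z^{kn}$ of an irreducible representation of $\SU(kn)$ so that $0$ is a median of its coordinates, and call $\sum_i|\lambda_i|$ its \emph{level}. The level of an irreducible representation of $G$ is the sum of the levels of its tensor factors. By a \emph{tensor space of length $p$} we mean a tensor product of $p$ spaces $\C^k\otimes\C^{n_x}$ (repetitions allowed), on each of which $G$ acts by the standard representation of $\SU(kn_x)$ or by its complex conjugate. An irreducible representation of level $\ell$ embeds in a tensor space of length $\ell$.

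\begin{lem}\label{l:level}
In an irreducible representation of level $\ell$ we have $\ell/2\le\cC\le2\ell^2$ and $\Omega\ge\ell$.
\end{lem}

\begin{proof}
It suffices to consider a single factor $\SU(kn)$. Let $\lambda^0$ be $\lambda$ minus its mean. The usual formula for the Casimir operator reads
\[
kn\,\cC=\|\lambda^0\|^2+\sum_{i<j}|\lambda_i-\lambda_j|.
\]
Since $0$ is a median, $\sum_i|\lambda_i-\lambda_j|\ge\ell$ for each $j$. So the last sum lies between $kn\ell/2$ and $kn\ell$. Also $\|\lambda^0\|\le\ell$. This proves the first assertion.

The difference $kn\,\cC-n\Omega$ is the Casimir operator of the block diagonal subalgebra $\mathfrak{gl}_n^k$. On a component with highest weight $\kappa$ it equals $\|\kappa^0\|^2+\sum|\kappa_i-\kappa_j|$, where the sum runs over pairs $i<j$ in a common block. The weight $\kappa$ lies in the convex hull of the permutations of $\lambda$, so this number is at most $\|\lambda^0\|^2+n\ell$. Hence $\Omega\ge(k/2-1)\ell\ge\ell$.
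\end{proof}

Now let the tuple be $\gamma$-expanding, and put $\theta=1-\gamma/(4m)$. The operator $\Phi(X)=\E_1\,w_xXw_{x'}^*$ on $n_x\times n_{x'}$ matrices is positive semidefinite for the Hilbert--Schmidt inner product. By Definition~\ref{d:exp} its norm is at most $\theta$, provided we remove the scalar matrices when $x=x'$. Consequently
\begin{equation}\label{e:mix}
\|(\E_t-\E_\infty)\,w_x\otimes\bar w_{x'}\|\le\theta^t .
\end{equation}

Call a unit vector $\xi$ in a tensor space \emph{flat} if its reduced density matrix $\sigma$ on each factor $\C^k\otimes\C^{n_x}$ satisfies $\Tr\sigma^2\le2/(kn_x)$. (Here $\sigma$ is the partial trace of the projection $\xi\xi^*$ over the other factors.) The set of flat vectors is $G$-invariant. If $\xi$ is flat and a contraction $X\in M_{n_x}$ acts on the space $\C^{n_x}$ in one factor, then
\begin{equation}\label{e:flat}
\|X\xi\|^4=\bigl(\Tr\sigma(1\otimes X^*X)\bigr)^2\le2\tau(X^*X).
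\end{equation}

\begin{lem}\label{l:mix}
If $\xi$ is a flat vector in a tensor space of length $p$, then $\|(\Omega_{2t}-\Omega)\xi\|\le3k^2p^2\theta^{t/4}$ for every $t\ge1$.
\end{lem}

\begin{proof}
The operator $J(E_{ab}\otimes w)$, $a\ne b$, is a sum of $p$ terms, equal to $E_{ab}\otimes w_x$ on a standard factor and to $-E_{ba}\otimes w_x^{\mathsf T}$ on a conjugate one. Expand $|J(E_{ab}\otimes w)|^2$. The diagonal terms do not depend on $w$. Each cross term is the tensor product of a contraction independent of $w$ with one of
\[
w_x^*\otimes w_{x'}^{\mathsf T},\qquad\bar w_x\otimes w_{x'},\qquad w_x^*\otimes w_{x'},\qquad\bar w_x\otimes w_{x'}^{\mathsf T}.
\]
The first two are covered by \eqref{e:mix}. The fourth becomes the third if we exchange the factors and pass to the complex conjugate tuple, which is also $\gamma$-expanding. So it suffices to show that $K_t=\E_t\,w_x^*\otimes w_{x'}$ satisfies
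\[
\|(K_{2t}-K_\infty)\xi\|\le3\theta^{t/4}.
\]

Put $n=n_{x'}$. Transposition in the second factor multiplies norms by at most $n$. Hence \eqref{e:mix} gives $\|K_{2t}-K_\infty\|\le n\theta^{2t}$, which is enough when $n\le\theta^{-t}$.

Suppose that $n>\theta^{-t}$. The operator $K_\infty$ is either $0$ or the flip divided by $n$, so $\|K_\infty\|\le\theta^t$. Let $\alpha,\alpha',\beta$ be independent words with law $\mu^t$. Writing $w=\alpha\beta$, we get $K_{2t}=\E\,(\beta_x^*\otimes1)K_t(1\otimes\beta_{x'})$. With $\Phi$ acting on $M_{n_{x'}}$, it follows that
\begin{align*}
\|K_{2t}\xi\|^2&\le\E\|K_t(1\otimes\beta_{x'})\xi\|^2
=\E\bigl((\alpha'_x\alpha_x^*\otimes\Phi^t(\alpha'^{\,*}_{x'}\alpha_{x'}))\xi,\xi\bigr)\\
&\le\E_{2t}\|(1\otimes\Phi^t(w_{x'}))\xi\|.
\end{align*}
Now $\tau(|\Phi^t(w_{x'})|^2)\le\theta^{2t}+|\tau(w_{x'})|^2$, and
\[
\E_{2t}|\tau(w_{x'})|^2=n^{-2}\Tr\Phi^{2t}\le n^{-2}+\theta^{2t}\le2\theta^{2t}.
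\]
Jensen's inequality and \eqref{e:flat} give $\|K_{2t}\xi\|^8\le6\theta^{2t}$. Thus $\|K_{2t}\xi\|\le2\theta^{t/4}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:lift}]
Put $\rho=\theta^{1/128}$ and $k_0=k_1(m,\rho)$. Let $k\ge k_0$, and let $M$ and $\eps_1$ be as in Proposition~\ref{p:drift}. Choose an integer $r\ge5k^2$ such that
\begin{equation}\label{e:r}
\frac2q+\Bigl(\frac{4Mp^{1/4}}q\Bigr)^{1/2}<\frac14\qquad\text{whenever }p\ge r\text{ and }q=\sqrt{p/8}.
\end{equation}
Then choose $\eta>0$ with $\eta\le(1-\theta)/(4k)$ and $4r\sqrt{rm\eta}\le\eps_1$. All these numbers depend only on $m$, $\gamma$ and $k$.

In any representation $\pi$, let $P_L$ be the projection onto the $L$-invariant vectors, and put $P=P_L\sum_u\mu(u)\pi(d(u))P_L$. We show that $P\le1-\eta$ in every non-trivial irreducible representation. The same inequality then holds in every representation without non-zero invariant vectors. Since $\|Pv-v\|\le3|v|_{L\cup d(S)}$, the theorem follows with $\eps=\eta/3$.

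Let $\pi$ be irreducible and non-trivial. It factors through a finite subproduct, so we may assume that $I$ is finite. Embed $\pi$ in a tensor space whose length is the level $\ell\ge1$ of $\pi$. Suppose that $Pv=\lambda v$ for a unit vector $v$ and some $\lambda>1-\eta$. Then $v$ is $L$-invariant, and $|v|_{d(S)}\le\sqrt{8m\eta}$ because $\sum_u\mu(u)\|\pi(d(u))v-v\|^2=2(1-\lambda)$.

{\em Step 1: $v$ is flat.} The vector $\lambda v$ is the average of the vectors $v_{h,u}=\pi(hd(u))v$ over $h\in L$ and $u\sim\mu$. Hence $\lambda^2vv^*\le\E\,v_{h,u}v_{h,u}^*$. By $L$-invariance, the reduced density matrix of $v$ on a factor $\C^k\otimes\C^n$ has the form $k^{-1}1\otimes\sigma_0$. Taking the partial trace onto $\C^n$ we get
\[
\lambda^2\sigma_0\le(1-\tfrac1k)\sigma_0+\tfrac1k\Phi(\sigma_0),
\]
where $\Phi$ is defined by the conjugate tuple if the factor is a conjugate one. Multiply by $\sigma_0$ and take the trace:
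\[
\frac{1-\theta}k\Bigl(\Tr\sigma_0^2-\frac1n\Bigr)\le(1-\lambda^2)\Tr\sigma_0^2\le\frac{1-\theta}{2k}\Tr\sigma_0^2 .
\]
So $\Tr\sigma_0^2\le2/n$, as required.

{\em Step 2: raising the level.} The vector $\xi=v^{\otimes r}$ is flat in a tensor space of length $p=r\ell$. Let $c\ge\ell/2$ be the value of $\cC$ in $\pi$, and write $\cC=\sum_iJ(H_i)^2$ with $H_i$ Hermitian. In $\pi^{\otimes r}$ we have $\cC\le r^2c$ and
\[
\cC[\xi]=rc+r(r-1)\sum_i(J(H_i)v,v)^2\ge rc .
\]
Let $\Pi$ be the spectral projection of $\cC$ in $\pi^{\otimes r}$ for the interval $[rc/2,\infty)$. Then $\|\Pi\xi\|^2\ge1/(2r)$. Let $\pi'$ be the subrepresentation on the range of $\Pi$, and put $v'=\Pi\xi/\|\Pi\xi\|$.

By Lemma~\ref{l:level}, every irreducible component of $\pi'$ has level at least $q=\sqrt{p/8}$, and so $\Omega\ge q$ in $\pi'$. The vector $v'$ is $L$-invariant, and $|v'|_{d(S)}\le\sqrt{2r}\,r\sqrt{8m\eta}\le\eps_1$. Proposition~\ref{p:drift} provides a vector $y$ in $\pi'$ with $\|y\|\le1$, $(y,v')\ge1/4$ and $R[y]\le M$.

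{\em Step 3: the contradiction.} Let $t$ be the least integer with $\theta^t\le p^{-16}$. Then $\rho^{-2t}=\theta^{-t/64}\le2p^{1/4}$, so
\[
\Omega_{2t}[y]\le2Mp^{1/4}.
\]
The projection $\Pi$ commutes with $G$, $\Omega_{2t}$ and $\Omega$. Hence Lemma~\ref{l:mix} gives, for every $g\in G$,
\[
\|(\Omega_{2t}-\Omega)\pi'(g)v'\|\le\sqrt{2r}\cdot3k^2p^{-2}\le p^{-1/2}\le1/q .
\]
The vector $\zeta=\int_0^1e^{-s\Omega}v'\,ds$ lies in the closed convex hull of the orbit of $v'$, so $\|(\Omega_{2t}-\Omega)\zeta\|\le1/q$ as well. Moreover $\|\zeta\|\le1/q\le1$ and $\Omega\zeta=(1-e^{-\Omega})v'$. It follows that
\[
\|\Omega_{2t}\zeta-v'\|\le2/q,\qquad\Omega_{2t}[\zeta]\le2/q .
\]
Therefore
\[
\frac14\le(y,v')\le\frac2q+\Omega_{2t}[y]^{1/2}\,\Omega_{2t}[\zeta]^{1/2}\le\frac2q+\Bigl(\frac{4Mp^{1/4}}q\Bigr)^{1/2},
\]
which contradicts \eqref{e:r}.
\end{proof}

\begin{rem}\label{r:nec}
The hypothesis of Theorem~\ref{t:lift} is necessary. Let $X$ be as in Definition~\ref{d:exp}. In the representation on $kn_x\times kn_{x'}$ matrices, $1\otimes X$ is $L$-invariant and orthogonal to the invariant vectors, and $d(u_j)$ moves it by $\|u_{j,x}X-Xu_{j,x'}\|_\HS$.
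\end{rem}

\section{Compact connected groups}

We now prove the classification.

\begin{thm}\label{t:class}
For a compact connected group $K$ the following are equivalent:
\begin{enumerate}
\item[(a)] some countable dense subgroup of $K$ has property (T) in the induced topology;
\item[(b)] $K$ has a finite Kazhdan set;
\item[(c)] $\widehat K_1$ is trivial, and there is a constant $a$ such that $s_d(K)\le a^d$ for all $d$.
\end{enumerate}
In this case the size of the Kazhdan set and its constant can be chosen to depend only on $a$. If $K$ is a product of simply connected simple Lie groups, these conditions are also equivalent to
\begin{enumerate}
\item[(d)] there is a constant $a'$ such that $|\widehat K_n|\le(a')^{n^2}$ for all $n$.
\end{enumerate}
\end{thm}

Two lemmas are needed. The first produces one group with very many factors. Expanding families of this size were first obtained by Pisier \cite{Pis}; we give a short construction that also separates different dimensions. For a prime $p$ put $n_p=p^2+p$, and let $\sigma_p$ be the representation of $\SL_3(\Z)$ on the functions with sum zero on the projective plane over $\mathbb F_p$. It is irreducible because the action is doubly transitive, and it takes values in $\SU(n_p)$ because $\SL_3(\Z)$ is perfect.

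\begin{lem}\label{l:many}
There are an integer $k\ge4$, a number $c>0$ and disjoint finite sets $I_p$ with $|I_p|\ge e^{cn_p^2}$ such that $P=\prod_p\SU(kn_p)^{I_p}$ has a finite Kazhdan set.
\end{lem}

\begin{proof}
Let $I_p$ be a maximal subset of $\SU(n_p)$ whose points are at mutual Hilbert--Schmidt distance at least $\sqrt{n_p}$. In $\SU(n)$, the open ball of radius $\sqrt n$ about $1$ is the set $\{g:\operatorname{Re}\Tr g>n/2\}$. By concentration of measure \cite{GM}, \cite[\S4.4]{AGZ}, its Haar measure is at most $e^{-cn^2}$ for an absolute constant $c>0$. Hence $|I_p|\ge e^{cn_p^2}$.

Let $s_1,\dots,s_{m-1}$ generate $\SL_3(\Z)$. For $x\in I_p$ put $n_x=n_p$, $u_{j,x}=\sigma_p(s_j)$ for $j<m$, and $u_{m,x}=x$. Let $x,x'$ and $X$ be as in Definition~\ref{d:exp}. Write $X=X_0+X_1$, where $X_0$ is the orthogonal projection of $X$ onto the $\SL_3(\Z)$-intertwiners. Property (T) of $\SL_3(\Z)$ gives an absolute constant $\gamma_0>0$ with
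\[
\sum_{j<m}\|u_{j,x}X-Xu_{j,x'}\|_\HS^2\ge\gamma_0\|X_1\|_\HS^2 .
\]
By Schur's lemma, $X_0=0$ unless $x$ and $x'$ are distinct points of the same $I_p$. In that case $X_0$ is scalar, and
\[
\|X_0\|_\HS\le\|xX_0-X_0x'\|_\HS\le\|xX-Xx'\|_\HS+2\|X_1\|_\HS .
\]
So the tuple is $\gamma$-expanding for some $\gamma>0$, and Theorem~\ref{t:lift} applies. By (K1) we may replace $\SU(k)$ by a finite Kazhdan set of $\SU(k)$.
\end{proof}

The second lemma is a compact analogue of Nikolov's decomposition of finite classical groups \cite{Nik}.

\begin{lem}\label{l:product}
There is an absolute constant $l$ with the following property. If $G$ is a simply connected compact simple Lie group of rank $r$, and $9\le n\le r\le4n$, then there is a continuous homomorphism $\varphi:\SU(n)\to G$ such that $G$ is a product of $l$ conjugates of $H=\varphi(\SU(n))$.
\end{lem}

\begin{proof}
The group $G$ is classical. Fix a maximal torus $T$ and use the standard notation for the roots. The roots $e_i-e_j$ define a homomorphism $\SU(r')\to G$, where $r'=r+1$ in type $A$ and $r'=r$ otherwise. Let $\varphi$ be its restriction to $\SU(n)$. Call a set \emph{small} if it lies in a product of an absolutely bounded number of conjugates of $H$. The image of the special unitary group on any set of at most $n$ coordinates lies in one such conjugate.

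The torus $T$ is the product of the coroot circles of the roots $e_i-e_{i+1}$ and, outside type $A$, of $e_1+e_2$. The last root is conjugate to $e_1-e_2$ under the Weyl group. Hence $T$ is small.

Suppose that $K_1\subseteq K_2$ are closed connected subgroups of $G$ whose Lie algebras form a symmetric pair. The Cartan decomposition \cite[Chapter V]{Hel} gives $K_2=K_1T'K_1$ for some torus $T'$, and $T'$ lies in a conjugate of $T$. So $K_2$ is small if $K_1$ is.

Split the $r'$ coordinates into eight blocks of size at most $n$. The group generated by $T$ and the special unitary groups of the blocks is small. Merging the blocks in pairs three times, we pass through symmetric pairs to the group generated by $T$ and $\SU(r')$. In type $A$ this is $G$. In the other types we reach $G$ through at most two of the symmetric pairs $\mathfrak u(r)\subset\mathfrak{sp}(r)$, $\mathfrak u(r)\subset\mathfrak{so}(2r)$ and $\mathfrak{so}(2r)\subset\mathfrak{so}(2r+1)$.
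\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:class}]
The implication (b)$\Rightarrow$(a) is (K4). For the converse, let $G$ be a countable dense subgroup with property (T). By \cite[Remark~6.4 and Theorem~6.5]{FHU}, there are a finite set $Q\subseteq G$ and $\eps>0$ such that $\max_Q|f-1|\ge\eps$ for every function $f$ of positive type on $K$ with integral zero. Applying this to $f(g)=(\pi(g)v,v)$, we see that $Q$ is a Kazhdan set.

(b)$\Rightarrow$(c) and (d). We use the packing argument of \cite{Was,HRV}. Let $Q$ be a finite Kazhdan set with constant $\eps\le1$. If $\pi$ and $\pi'$ are inequivalent irreducible representations on the same space, then
\begin{equation}\label{e:sep}
\max_{g\in Q}\|\pi(g)-\pi'(g)\|\ge\eps .
\end{equation}
Otherwise the normalized identity matrix would be a unit vector $v$ with $|v|_Q<\eps$ in $\pi\otimes\bar\pi'$. The unit ball of $M_n$ in the operator norm is covered by $(C/\eps)^{2n^2}$ sets of diameter less than $\eps/2$, with $C$ absolute. Hence $|\widehat K_n|\le(C/\eps)^{2n^2|Q|}$, which is (d). In particular the torsion-free group $\widehat K_1$ is finite, and so it is trivial.

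Let $H$ be a compact simple Lie group with trivial center and of dimension at most $d$. Its universal cover has a non-trivial irreducible representation $\sigma$ of dimension $n\le16\sqrt d$: take the defining representation in the classical cases and the adjoint one in the exceptional cases. We have $\|\operatorname{Ad}g-\operatorname{Ad}g'\|\le2\|\sigma(g)-\sigma(g')\|$. So $\operatorname{Ad}H$ is covered by $(C/\eps)^{512d}$ sets of diameter less than $\eps$. Surjections $K\to H$ with distinct kernels give inequivalent irreducible representations on the complexified Lie algebra of $H$. By \eqref{e:sep} there are at most $(C/\eps)^{512d|Q|}$ such kernels. There are $O(d)$ choices of $H$, and (c) follows.

(d)$\Rightarrow$(c) for products of simply connected simple groups. Here $\widehat K_1$ is trivial, and $s_d(K)$ is the number of factors of dimension at most $d$. Each of these factors contributes its own irreducible representation of dimension at most $16\sqrt d$.

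(c)$\Rightarrow$(b). Since $\widehat K_1$ is trivial, $K$ is the quotient of a product $\prod_{x\in X}G_x$ of simply connected simple Lie groups by a central subgroup \cite[Chapter~9]{HM}. The groups $G_x/Z(G_x)$ are quotients of $K$ with distinct kernels, so at most $a^d$ factors have dimension at most $d$. Kazhdan sets pass to quotients, so we may assume that $K$ is the product itself.

Let $k$, $c$, $I_p$ and $P$ be as in Lemma~\ref{l:many}, and fix a finite Kazhdan set $Q_0$ of $P$. The factors of rank less than $kn_2=6k$ belong to finitely many isomorphism types, and their number is bounded in terms of $a$. Each has a finite Kazhdan set. By (K1) and (K2), the union of Kazhdan sets of the factors of a finite direct product is a Kazhdan set. We may therefore assume that all ranks are at least $6k$.

{\em Step 1.} Let $X_p$ be the set of those $x$ for which $p$ is the largest prime with $kn_p\le\operatorname{rank}G_x$. For $x\in X_p$, Bertrand's postulate gives $\operatorname{rank}G_x\le4kn_p$, so $\dim G_x\le48k^2n_p^2$. Hence $|X_p|\le|I_p|^b$ for an integer $b\ge2$ that depends only on $a$. Choose injections
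\[
X_p\to I_p^b,\qquad x\mapsto(i_1(x),\dots,i_b(x)).
\]
Lemma~\ref{l:product} gives homomorphisms $\varphi_x:\SU(kn_p)\to G_x$, with images $H_x$, and elements $c_1,\dots,c_l\in K$ such that
\begin{equation}\label{e:prod}
G_x=(c_1H_xc_1^{-1})\cdots(c_lH_xc_l^{-1})\qquad\text{for every }x .
\end{equation}
Define continuous homomorphisms $\psi_1,\dots,\psi_b:P\to K$ by $\psi_j(g)_x=\varphi_x(g_{i_j(x)})$, and put
\[
Q=\psi_1(Q_0)\cup\dots\cup\psi_b(Q_0)\cup\{c_1,\dots,c_l\}.
\]
(For finite groups, the same device for increasing the number of factors appears in \cite{LS}.)

{\em Step 2.} Let $v$ be a vector in a representation of $K$. In this step $C$ denotes constants that depend only on $a$. By (K1), $|v|_{\psi_j(P)}\le C|v|_Q$ for each $j$. Fix $x\in X_p$ and $g_1,\dots,g_b\in\SU(kn_p)$. Let $\hat g_j\in P$ have the coordinate $g_j$ at $i_j(x)$ and the coordinate $1$ elsewhere. The iterated commutator
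\[
[\psi_1(\hat g_1),[\psi_2(\hat g_2),\dots,\psi_b(\hat g_b)]]
\]
is trivial at every coordinate other than $x$, because at least one of its entries is trivial there. At $x$ it equals $\varphi_x([g_1,[g_2,\dots,g_b]])$. Every element of a special unitary group is a commutator, so we obtain all of $H_x$ in this way. Thus $|v|_{H_x}\le C|v|_Q$, and by \eqref{e:prod}
\[
|v|_{G_x}\le C|v|_Q\qquad\text{for every }x .
\]

Suppose now that the representation is irreducible, $\|v\|=1$ and $|v|_Q<1/C$. By (K2), each normal subgroup $G_x$ fixes a non-zero vector, and hence acts trivially. These subgroups generate a dense subgroup of $K$, so the representation is trivial. By (K3), $Q$ is a Kazhdan set, with size and constant depending only on $a$.
\end{proof}

A finite Kazhdan set has a spectral gap on the functions of mean zero in $L^2(K)$, and this implies uniqueness of the invariant mean \cite{Ros}.

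\begin{cor}\label{c:mean}
If a compact connected group $K$ satisfies condition (c), then the Haar integral is the only left-invariant mean on $L^\infty(K)$.
\end{cor}

Bekka's theorem quoted in the Introduction gives another consequence.

\begin{cor}
A connected locally compact group has a finite Kazhdan set if and only if it has property (T) and its Bohr compactification satisfies condition (c).
\end{cor}

\section{Dense subgroups with property (T)}

The subgroups obtained so far have property (T) in their precompact topology. For a smaller product we can obtain property (T) in the discrete topology.

\begin{thm}\label{t:discrete}
The group $\prod_p\SU(24n_p)$ has a dense subgroup which has property (T) as a discrete group.
\end{thm}

The proof uses a spectral argument of the kind introduced by Garland \cite{Gar}. Let $\mathcal L$ be the set of the $120$ lines in $\R^8$ spanned by the roots of $E_8$. Each line is orthogonal to $63$ others and makes the angle $\pi/3$ with the remaining ones. A \emph{frame} is a set of eight mutually orthogonal lines of $\mathcal L$. Frames exist, and the Weyl group is transitive on lines and on ordered pairs of orthogonal lines.

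\begin{lem}\label{l:E8}
Let $\Lambda$ and $\Gamma$ be discrete groups, and let $\delta$ and $\delta_e$ $(e\in\mathcal L)$ be homomorphisms $\Lambda\to\Gamma$. Suppose that the groups $\delta_e(\Lambda)$ generate $\Gamma$, that $\delta_e(\Lambda)$ commutes with $\delta_f(\Lambda)$ when $e\perp f$, and that $\prod_{e\in\mathcal F}\delta_e=\delta$ for every frame $\mathcal F$. If $\Lambda$ has property (T), then so does $\Gamma$.
\end{lem}

\begin{proof}
Take a representation of $\Gamma$ without non-zero invariant vectors. Let $1-q_e$ and $1-q$ be the projections onto the vectors fixed by $\delta_e(\Lambda)$ and by $\delta(\Lambda)$. If $e\perp f$, then $q_e$ commutes with $q_f$. Also $q$ commutes with every $q_e$, because $\delta(\Lambda)$ normalizes $\delta_e(\Lambda)$. Let $T$ be the average of the $q_e$, and let $T'$ be the average of $q_eq_f$ over orthogonal pairs. The operator $T$ has trivial kernel.

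For a frame $\mathcal F$ put $N_{\mathcal F}=\sum_{e\in\mathcal F}q_e$. Its spectrum consists of integers, and its kernel is fixed by $\delta(\Lambda)$. So $N_{\mathcal F}\ge q$, and averaging over frames gives $T\ge q/8$. On a joint eigenspace where exactly one $q_e$, $e\in\mathcal F$, equals $1$, the homomorphism $\delta$ acts as $\delta_e$ and fixes no non-zero vector. So on $\ker q$ the operator $N_{\mathcal F}$ does not have the eigenvalue $1$, and $N_{\mathcal F}^2-N_{\mathcal F}\ge N_{\mathcal F}$ there. Averaging gives $7T'\ge T$ on $\ker q$.

The adjacency matrix of the orthogonality graph has entries $1+3\cdot\mathbf 1_{e=f}-4\cos^2(e,f)$, and the matrix $(\cos^2(e,f))$ is positive semidefinite. Hence
\[
\sum_{e\perp f}q_eq_f\le\Bigl(\sum_eq_e\Bigr)^2+3\sum_eq_e,
\]
that is, $21T'\le40T^2+T$. On $\ker q$ we get $T^2\ge T/20$. It follows that $T\ge1/20$ on the whole space. So every unit vector $v$ satisfies $\|q_ev\|^2\ge1/20$ for some $e$. Consequently, if $Q$ is a finite Kazhdan set of $\Lambda$, then $\bigcup_e\delta_e(Q)$ is a Kazhdan set of $\Gamma$.
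\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:discrete}]
Let $\Lambda_1$ be a dense subgroup of $\SU(3)$ which has property (T) as a discrete group \cite{Mar}. One may take $\SU_3(\Z[i,1/5])$, which is a lattice in $\SL_3(\mathbb Q_5)$. Put $\Lambda=\Lambda_1\times\SL_3(\Z)$, and let $P_e\in M_8$ be the projection onto $e$. Define $\delta_e(g,s)\in\prod_p\SU(24n_p)$ to have $p$-th coordinate
\[
g\otimes P_e\otimes\sigma_p(s)+1\otimes(1-P_e)\otimes1 .
\]
By Lemma~\ref{l:E8}, the group $\Gamma$ generated by these elements has property (T).

To prove density, fix a finite set of primes. Let $B$ be the sum of the corresponding algebras $M_{n_p}$, and let $\sigma=\bigoplus\sigma_p$. Let $\mathfrak h\subseteq M_3\otimes M_8\otimes B$ be the complexified Lie algebra of the closure of the image of $\Gamma$. It is invariant under conjugation by $\SU(3)\otimes1\otimes1$. Put
\[
\mathcal A=\{X\in M_8\otimes B:\mathfrak{sl}_3\otimes X\subseteq\mathfrak h\}.
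\]
The identity $[E_{12}\otimes X,E_{23}\otimes Y]=E_{13}\otimes XY$ shows that $\mathcal A$ is an algebra. It contains every $P_e\otimes1$, and hence $M_8\otimes1$. It is stable under conjugation by $\delta_e(1,s)$, so it contains $P_eM_8(1-P_e)\otimes\sigma(s)$. By Burnside's theorem the elements $\sigma(s)$ span $B$. Thus $\mathcal A=M_8\otimes B$. Finally, $\mathfrak h$ contains
\[
\sum_{a\ne b}[E_{ab}\otimes X,E_{ba}\otimes Y]=2\cdot1\otimes[X,Y]
\]
for all $X,Y\in\mathcal A$. So $\mathfrak h=\bigoplus\mathfrak{sl}_{24n_p}$, and $\Gamma$ is dense.
\end{proof}

Our last result concerns Abelian groups, where \cite[Theorem~6.1]{FHU} rules out countable examples.

\begin{thm}\label{t:abelian}
There is a non-compact precompact Abelian group with property (T).
\end{thm}

\begin{proof}
We use small-bias sets of the kind constructed in \cite{AGHP}. For $n\ge1$ choose a prime $p_n\ge2n$ and put $A_n=\mathbb F_{p_n}^n$. Let $\mu_n$ be the law of $(b,ba,\dots,ba^{n-1})$, where $a$ and $b$ are independent and uniform in $\mathbb F_{p_n}$, and let $S_n$ be its support. A non-trivial Fourier coefficient of $\mu_n$ is the probability that a non-zero polynomial of degree less than $n$ vanishes at $a$. It therefore lies in $[0,1/2]$. The same then holds for the product measure on $K=\prod A_n$. Hence the compact set $Q=\prod S_n$ is a Kazhdan set of $K$ with constant $1/2$. By (K4), the subgroup $G$ generated by $Q$ is dense and has property (T).

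The sums of $j$ elements of $Q\cup(-Q)$ form a compact set whose projection to $A_n$ has at most $p_n^{3j}$ points. This projection is proper for all $n>3j$, so the set is nowhere dense. By Baire's theorem $G\ne K$, so $G$ is not compact.
\end{proof}

\section{Questions}

Theorem~\ref{t:class} shows that the bound $e^{O(n^2)}$ is sharp for groups with a finite Kazhdan set. It does not decide the discrete case, since it says nothing about the discontinuous representations of our precompact groups.

\begin{question}
Is there a discrete group $\Gamma$ with property (T) and a constant $c>0$ such that $|\widehat\Gamma_n|\ge e^{cn^2}$ for infinitely many $n$? Which compact connected groups contain a dense subgroup that has property (T) as a discrete group?
\end{question}

\begin{question}
Can $k_0$ in Theorem~\ref{t:lift} be chosen independently of $m$ and $\gamma$?
\end{question}

\end{document}
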